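# Monodromy Filtration and Nondegeneracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a projective semistable degeneration in mixed characteristic, we show that Deligne's conjecture on the monodromy filtration holds for the generic fiber and its transversal linear sections if and only if the canonical pairing is nondegenerate on the primitive classes in the image of the Čech restriction morphism. This proves the criterion proposed by Rapoport and Zink with no inductive hypothesis, and gives a converse to the criterion of M. Saito in every dimension. If the strata satisfy the standard conjecture of Lefschetz type, these conditions hold exactly when the restriction morphism is split by an algebraic correspondence.

## Introduction

Let $R$ be a henselian discrete valuation ring of mixed characteristic, with fraction field $K$ and finite residue field $k$. Let $X$ be projective and strictly semistable over $R$, of pure relative dimension $n$. Fix an ample class $L$ on $X$ and a prime $l\ne\operatorname{char}k$. The spectral sequence of Rapoport and Zink [14] defines the weight filtration $W$ on $H^m(X_{\bar K},\mathbb Q_l)$. We write $N$ for the logarithm of the monodromy, and omit Tate twists. The conjecture of Deligne [3] takes the following form.

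**0.1. Conjecture.** For all $m$ and all $i>0$, the morphism
$$N^i:\operatorname{Gr}^W_{m+i}H^m(X_{\bar K},\mathbb Q_l)\to \operatorname{Gr}^W_{m-i}H^m(X_{\bar K},\mathbb Q_l)$$
is bijective.

Known cases include $n\le2$ [14], certain threefolds [7], $p$-adically uniformized varieties [8], and complete intersections in toric varieties [16]. Recent preprints treat hyper-Kähler varieties [6] and degenerations whose special fiber lifts to characteristic zero [12]. Esnault and Kerz [5] reduce the problem, by induction on the dimension, to one about perverse sheaves on the projective line.

Let $Y^{(i)}$ be the disjoint union of the $i$-fold intersections of components of the special fiber, taken over $\bar k$. Denote by $\rho$ and $\gamma$ the alternating sums of the restriction and Gysin morphisms between the cohomology groups of these strata. On a stratum of dimension $d$, the *canonical pairing* on $H^m$, for $m\le d$, is $\int L^{d-m}xy$.

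Rapoport and Zink suggested that (0.1) should follow from the nondegeneracy on $\operatorname{Im}\rho$ of a pairing obtained from this one by changes of sign, see (4.1). M. Saito [15, 0.2] deduced (0.1) from the nondegeneracy of the canonical pairing on the primitive classes of both $\operatorname{Im}\rho$ and $\operatorname{Im}\gamma$. He dispensed with $\gamma$ when (0.1) is known for a hyperplane section [15, 0.3], and obtained a converse for $n=3$.

By a *flag* we mean a sequence $X=X_0\supset X_1\supset\dots\supset X_n$, where $X_{a+1}$ is cut out in $X_a$ by a section of a positive multiple of $L$ and is transversal to the strata of the special fiber of $X_a$. Flags exist, and their members are strictly semistable [10], [13].

**0.2. Theorem.** *The following conditions are equivalent.*

(a) *The canonical pairing is nondegenerate on $\operatorname{Im}\rho\cap H^m(Y^{(i)})^{\rm prim}$ for all $i,m$.*

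(b) *Condition* (a) *holds, and so does the same condition for $\operatorname{Im}\gamma$.*

(c) *Conjecture* (0.1) *holds for all members of one flag.*

(d) *Conjecture* (0.1) *holds for all members of every flag.*

*They are satisfied if the modified pairing of Rapoport and Zink is nondegenerate on $\operatorname{Im}\rho$.*

Using alterations [2], the conjecture in all dimensions $\le n$ is therefore equivalent to (a) for all projective strictly semistable schemes of relative dimension $\le n$. We can also identify the obstruction at the first dimension where it might occur.

**0.3. Theorem.** *Suppose that* (0.1) *holds for the members $X_1,\dots,X_n$ of a flag. Then it holds for $X$ in degrees $m\ne n$. For $i>0$, the kernel of $N^i$ on $\operatorname{Gr}^W_{n+i}H^n(X_{\bar K},\mathbb Q_l)$ is isomorphic to the radical of the intersection pairing on*
$$\operatorname{Im}\rho\cap H^{n-i}(Y^{(i+1)})^{\rm prim}.$$

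In [15, 0.4], Conjecture (0.1) is derived from the standard conjectures for the strata and their squares, together with the coincidence of numerical and homological equivalence on $Y^{(i)}\times Y^{(i+1)}$. The next result isolates the part of this hypothesis which is needed.

**0.4. Theorem.** *Assume the standard conjecture of Lefschetz type for $Y^{(i)}$, $i\ge2$. Then the conditions of* (0.2) *follow from*

(e) *for each $\rho:H^m(Y^{(i)})\to H^m(Y^{(i+1)})$ there is an algebraic correspondence $\sigma$ in the opposite direction with $\rho\sigma\rho=\rho$.*

*If the conjecture of Lefschetz type also holds for $Y^{(1)}$, they are equivalent to* (e). *In particular, they are then independent of $L$.*

Correspondences have rational coefficients. By Jannsen's semisimplicity theorem [9], the equation in (e) can always be solved modulo numerical equivalence. So (e) follows from the last hypothesis of [15, 0.4]. The conjecture of Hodge index type is not assumed, and for $n=3$ the first assumption of (0.4) is automatic.

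Finally, we remove the restriction on $l$ and the hypothesis on $\gamma$ from [15, 5.4].

**0.5. Corollary.** *Suppose that, for all $i,m\ge2$, each Frobenius eigenvalue on $\operatorname{Im}\rho\cap H^m(Y^{(i)})^{\rm prim}$ is a simple eigenvalue on $H^m(Y^{(i)})^{\rm prim}$. Then* (0.1) *holds for $X$, whatever the prime $l\neq\operatorname{char}k$ at which the hypothesis is made.*

We do not prove Conjecture (0.1) in general. By (0.4), when the strata satisfy the conjecture of Lefschetz type, a proof for a whole flag would produce the algebraic splittings in (e).

Sect. 1 contains the linear algebra. It builds on [15, Sect. 1]; see also [7, Sect. 4] for threefolds. Theorems (0.2) and (0.3) are proved in Sect. 2. Sect. 3 supplies a weak form of the Hodge index inequality, used in Sect. 4 for (0.4). Corollary (0.5) is proved in Sect. 5.

## 1. Adjoint Morphisms of Degree One

**1.1.** A *Lefschetz module* is a finite dimensional graded vector space $U$ with an operator $L$ of degree $2$ such that $L^a:U^{-a}\to U^a$ is bijective for $a\ge0$. Its primitive part $U^{-a}_{\rm prim}$ is the kernel of $L^{a+1}$ on $U^{-a}$.

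Let $f:U\to V$ and $g:V\to U$ be morphisms of degree $1$ between Lefschetz modules, commuting with $L$. For $a\ge0$ put
$$I(a)=\operatorname{Im}f\cap V^{-a}_{\rm prim},\qquad J(a)=\operatorname{Im}g\cap U^{-a}_{\rm prim}.$$
Let $\tilde I\subset V$ and $\tilde J\subset U$ be the $L$-stable subspaces generated by all the $I(a)$ and all the $J(a)$ respectively. Upper indices denote degrees.

**1.2. Lemma** ([15, 1.2–3]). *If $\dim(\operatorname{Im}f)^{j+1}=\dim(\operatorname{Im}g)^{-j}$ for every $j$, then*
$$\dim(\operatorname{Im}f)^j=\dim\tilde I^j+\dim\tilde J^{j-1},\qquad \dim(\operatorname{Im}g)^j=\dim\tilde J^j+\dim\tilde I^{j-1}.$$

*Proof.* We recall the argument, since we will need it in the absence of pairings. By [15, 1.2], the dimensions of the graded pieces of $\operatorname{Im}f/\tilde I$ and of $\operatorname{Im}g/\tilde J$ are symmetric about degree $1$. Hence
$$u_j=\dim(\operatorname{Im}f/\tilde I)^{j+1}-\dim\tilde J^j,\qquad v_j=\dim(\operatorname{Im}g/\tilde J)^{j+1}-\dim\tilde I^j$$
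are even functions of $j$. The hypothesis gives $u_j=v_{j+1}$. Thus both have period $2$. Having finite support, they vanish. ∎

**1.3. Proposition.** *Let $U,V$ carry nondegenerate pairings between degrees $j$ and $-j$, symmetric up to sign, for which $L$ is self-adjoint and $f,g$ are adjoint up to sign. Assume $fgf=0$, and that $\langle x,L^ay\rangle$ is nondegenerate on $I(a)$ and $J(a)$ for all $a\ge1$. Put*
$$D^j=(\operatorname{Ker}g\cap\operatorname{Im}f)^j/(\operatorname{Im}fg)^j.$$
*Then*

(i) $(\operatorname{Im}f)^j=\tilde I^j\oplus(\operatorname{Im}fg)^j$ *for $j\le0$;*

(ii) $D^j=0$ *for $j<0$, and* $D^0\cong\tilde I^0\cap\operatorname{Ker}g=\operatorname{Rad}I(0)$;

(iii) $\dim D^1=\dim\operatorname{Rad}J(0)$.

*Proof.* Adjointness gives $\operatorname{Ker}g=(\operatorname{Im}f)^\perp$, $\operatorname{Ker}f=(\operatorname{Im}g)^\perp$ and $gfg=0$. In particular $\operatorname{Im}fg$ is orthogonal to $\operatorname{Im}f$, and the hypotheses are symmetric in $f,g$.

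Write $\tilde I=I'\oplus I(0)$ and $\tilde J=J'\oplus J(0)$, where $I',J'$ are generated by the $I(a),J(a)$ with $a\ge1$. These sums are orthogonal, and the pairings are nondegenerate on $I'$ and $J'$. So $g$ is injective on $I'$, and $f$ is injective on $J'$.

We claim that $f(J')\cap\tilde I=0$. Let $b\in J'$ be homogeneous, with $fb=x'+x$, where $x'\in I'$ and $x\in I(0)$. Both $fb$ and $x$ are orthogonal to $I'$, so $x'=0$. If $x\ne0$, then $b$ has degree $-1$ and $f(Lb)=Lx=0$. This gives $Lb=0$, hence $b=0$, a contradiction.

By (1.2) and symmetry we get, for $j\le0$,
$$(\operatorname{Im}f)^j=\tilde I^j\oplus f(J'^{\,j-1}),\qquad(\operatorname{Im}g)^j=\tilde J^j\oplus g(I'^{\,j-1}).\tag{1.3.1}$$
Since $fg(I')=0$, the second equality shows that
$$(\operatorname{Im}fg)^j=f(\tilde J^{j-1})\quad\text{for } j\le1.\tag{1.3.2}$$
This proves (i). It also gives $D^j\cong\tilde I^j\cap\operatorname{Ker}g$ for $j\le0$, which vanishes if $j<0$. By (i), an element of $\tilde I^0$ lies in $\operatorname{Ker}g$ exactly when it is orthogonal to $\tilde I^0$, that is, when it lies in $\operatorname{Rad}I(0)$. This proves (ii). In the same way $\tilde J^0\cap\operatorname{Ker}f=\operatorname{Rad}J(0)$.

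By (i), an element of $(\operatorname{Im}f)^1$ lies in $\operatorname{Ker}g$ exactly when it is orthogonal to $\tilde I^{-1}$. As $\tilde I^1$ and $\tilde I^{-1}$ are paired perfectly, (1.2) gives
$$\dim(\operatorname{Ker}g\cap\operatorname{Im}f)^1=\dim\tilde J^0.$$
By (1.3.2), $\dim(\operatorname{Im}fg)^1=\dim\tilde J^0-\dim\operatorname{Rad}J(0)$. This proves (iii). ∎

## 2. Weight Spectral Sequence and Linear Sections

**2.1.** We use the following facts, see [14] and [15, 2.1, 2.3]. Put
$$C_i^j=H^{n-i+j}(Y^{(i+1)},\mathbb Q_l)\quad(i\ge0),$$
and $C_i=0$ for $i<0$. By [4], each $C_i$ is a Lefschetz module, and it carries the Poincaré pairing $\langle\ ,\ \rangle$. The morphisms $\rho:C_i\to C_{i+1}$ and $\gamma:C_{i+1}\to C_i$ have degree $1$, commute with $L$, and are adjoint up to sign. They satisfy
$$\rho^2=0,\qquad\gamma^2=0,\qquad\rho\gamma=-\gamma\rho\ \text{ on } C_i\text{ for } i\ge1.$$
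Hence $\rho\gamma\rho=0$ and $\gamma\rho\gamma=0$.

The $E_1$-term is the direct sum of copies $N^aC_r$ of $C_r$ for $0\le a\le r$, with $N^{r+1}C_r=0$. Its grading and differential are
$$M_i^j=\bigoplus_{a\ge\max(0,-i)}N^aC_{i+2a}^j,\qquad d(N^ac)=N^a\gamma c+N^{a+1}\rho c.$$
Thus $d(M_i^j)\subset M_{i-1}^{j+1}$, and $N^i:M_i^j\to M_{-i}^j$ is bijective for $i\ge0$. Let $Z_i^j$ and $B_i^j$ be the cycles and boundaries. The spectral sequence degenerates at $E_2$, so
$$H_i^j:=Z_i^j/B_i^j=\operatorname{Gr}^W_{n+j+i}H^{n+j}(X_{\bar K},\mathbb Q_l).$$
The hard Lefschetz theorem and Poincaré duality on the generic fiber give
$$L^j:H_i^{-j}\xrightarrow{\ \sim\ }H_i^j\quad(j>0),\qquad (H_i^j)^\vee\cong H_{-i}^{-j}.\tag{2.1.1}$$
In particular $N^i:H_i^j\to H_{-i}^j$ is bijective as soon as it is injective.

For $i\ge1$ we apply Sect. 1 to $f=\rho:C_{i-1}\to C_i$ and $g=\gamma:C_i\to C_{i-1}$. The resulting spaces are denoted by $I_i(a)\subset C_i^{-a}$, $J_i(a)\subset C_{i-1}^{-a}$ and $D_i^j$.

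**2.2. Lemma** (cf. [15, 2.2]). *For $i\ge1$ we have*
$$B_{-i}^j=N^i(\rho C_{i-1}^{j-1}+B_i^j),\tag{2.2.1}$$
*and the kernel of $N^i$ on $H_i^j$ is a quotient of $D_i^j$.*

*If $i\ge0$ and $N^{i+1}:H_{i+1}^{j-1}\to H_{-i-1}^{j-1}$ is surjective, then*
$$B_i^j\cap C_i^j=\gamma\rho\,C_i^{j-2}.\tag{2.2.2}$$
*In this case, for $i\ge1$, the above kernel is isomorphic to $D_i^j$.*

*Proof.* We have $M_{-i+1}^{j-1}=N^{i-1}C_{i-1}^{j-1}\oplus N^iM_{i+1}^{j-1}$, and $d(N^{i-1}y)=N^i\rho y$ for $y\in C_{i-1}$. This gives (2.2.1). Since $d(\rho y)=\gamma\rho y$, the kernel of $N^i$ is the image of $\operatorname{Ker}\gamma\cap\operatorname{Im}\rho$ in $H_i^j$. The same formula shows that $\gamma\rho C_i$ consists of boundaries, and this space equals $\rho\gamma C_i$ for $i\ge1$.

Now let $z\in M_{i+1}^{j-1}$ with $dz\in C_i^j$. Then $N^{i+1}z$ is a cycle. By the surjectivity and (2.2.1) for $i+1$, we get $z\in Z_{i+1}^{j-1}+\rho C_i^{j-2}$. Hence $dz\in\gamma\rho C_i^{j-2}$. This proves (2.2.2), and the last assertion follows. ∎

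**2.3. Lemma.** *For $a\ge1$, restriction to $X_1$ identifies the spaces $(\operatorname{Im}\rho)^{-a}$, $I_i(a)$, $J_i(a)$ of $X$ with the spaces $(\operatorname{Im}\rho)^{-a+1}$, $I_i(a-1)$, $J_i(a-1)$ of $X_1$. It multiplies the canonical pairings by a nonzero constant.*

*Proof.* By transversality, restriction commutes with $\rho,\gamma,L$. By the weak Lefschetz theorem on the strata, $C_i^j(X)\to C_i^{j+1}(X_1)$ is bijective for $j\le-2$ and injective for $j=-1$. So it identifies the images of $\rho$ and of $\gamma$ in the stated degrees.

Dually, the Gysin morphism $C_i^{a+1}(X_1)\to C_i^{a+2}(X)$ is bijective. If $x'$ is the restriction of $x\in C_i^{-a}(X)$, this morphism sends $L^ax'$ to a nonzero constant times $L^{a+1}x$. Thus $x$ is primitive if and only if $x'$ is. The last assertion is the projection formula. ∎

**2.4. Proof of (0.2) and (0.3).** Consider the auxiliary condition

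(a′) no nonzero element of any $I_i(a)$ is orthogonal to $(\operatorname{Im}\rho)^{-a}$ for the canonical pairing.

Clearly (b) $\Rightarrow$ (a) $\Rightarrow$ (a′) and (d) $\Rightarrow$ (c). The hypothesis of Rapoport and Zink also implies (a′), because the two pairings agree up to sign when one argument is primitive.

We show by induction on $n$ that, for a given flag, each of (a′) and (c) implies both (b) and (c). This proves (0.2), since (a′) does not involve the flag. The case $n=0$ is trivial.

Either hypothesis passes to $X_1$; for (a′) this is (2.3). By induction, (0.1) holds for $X_1,\dots,X_n$, and (b) holds for $X_1$. By (2.3), all $I_i(a)$ and $J_i(a)$ with $a\ge1$ are then nondegenerate, so (1.3) applies.

By (1.3)(ii) and (2.2), $N^i$ is injective on $H_i^j$ for $j<0$. By (2.1.1) it is bijective for all $j\ne0$. The last assertion of (2.2) now gives
$$\operatorname{Ker}(N^i:H_i^0\to H_{-i}^0)\cong D_i^0\cong\operatorname{Rad}I_i(0).\tag{2.4.1}$$
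So far we have used only the conjecture for $X_1,\dots,X_n$. Thus (0.3) is proved as well.

Under (c), the left side of (2.4.1) vanishes. Under (a′), the right side vanishes, since $\operatorname{Rad}I_i(0)$ is orthogonal to $\operatorname{Im}\rho$ by (1.3)(ii). In both cases (0.1) holds for $X$, and all $I_i(0)$ are nondegenerate.

We may now apply (2.2) with $j=1$ to get $D_i^1=0$. By (1.3)(iii), all $J_i(0)$ are nondegenerate. This gives (b). ∎

For (0.4) we need one further consequence. Write $L^{-a}$ for the inverse of $L^a:C_i^{-a}\to C_i^a$, and define
$$T=\rho L^{-a-1}\gamma L^a\ \text{ on }C_i^{-a},\qquad T'=\gamma L^{-a-1}\rho L^a\ \text{ on }C_{i-1}^{-a}.$$

**2.5. Proposition.** *We have $T((\operatorname{Im}\rho)^{-a})\subset I_i(a)$ and $T'((\operatorname{Im}\gamma)^{-a})\subset J_i(a)$. Under the conditions of* (0.2), *$T$ is bijective on $I_i(a)$ and $T'$ is bijective on $J_i(a)$.*

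*Proof.* The inclusions follow from $L^{a+1}T=\rho\gamma L^a$, $L^{a+1}T'=\gamma\rho L^a$ and $\rho\gamma\rho=\gamma\rho\gamma=0$.

Assume the conditions of (0.2). By (b), $\gamma$ is injective on each $I_i(a)$ and $\rho$ is injective on each $J_i(a)$. By (c), (2.2.2) holds in all degrees.

Let $x\in I_i(a)$ with $Tx=0$, and put $y=L^{-a-1}\gamma L^ax\in C_{i-1}^{-a-1}$. Then $\rho y=0$. We also have $\gamma y=0$. This is trivial if $i=1$. If $i\ge2$, then $\gamma y\in J_{i-1}(a)$ since $\gamma^2=0$, while $\rho\gamma y=-\gamma\rho y=0$.

So $y$ is a cycle, and $L^{a+1}y=d(L^ax)$ is a boundary. By (2.1.1), $y$ is a boundary, and by (2.2.2), $y=\gamma\rho z$ for some $z$. Hence $L^ax-L^{a+1}\rho z$ is killed by $\gamma$, and so is orthogonal to $I_i(a)$. Its second term is orthogonal to $I_i(a)$ by primitivity. Therefore $x=0$ by (a).

Next let $x\in J_i(a)$ with $T'x=0$, and put $y=L^{-a-1}\rho L^ax$. Then $\gamma y=0$. Moreover $\rho y\in I_{i+1}(a)$ and $\gamma\rho y=-\rho\gamma y=0$, so $\rho y=0$. The element $L^{a+1}y$ lies in $\rho\gamma C_i=\gamma\rho C_i$, so it is a boundary. As before, $y=\rho\gamma z$ for some $z$. Then $L^ax-L^{a+1}\gamma z$ is orthogonal to $J_i(a)$, and $x=0$ by (b). ∎

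## 3. Semipositivity

Varieties in this section are smooth and projective over $\bar k$. The following inequality serves only as a tool. We include a proof and make no claim of priority for it. The idea of obtaining positivity from the hard Lefschetz theorem on a projective bundle goes back to Bloch and Gieseker [1].

**3.1. Proposition.** *Let $Z$ have dimension $2m$, let $L$ be ample, and let $\alpha\in H^{2m}(Z,\mathbb Q_l)$ be a rational algebraic class with $L\alpha=0$. Then $(-1)^m\alpha^2\ge0$.*

**3.2. Averages of Lefschetz forms.** Let $P$ be connected of dimension $d+c$, with $d$ even and $c>0$. Let $M\subset H^\bullet(P,\mathbb Q_l)$ be a graded subspace, zero in degrees $>d+2c$. Let $V\subset M^d$ be paired perfectly with $M^{d+2c}$.

Let $D(x)$, $-1\le x\le1$, be a segment joining two rational ample classes $D_\pm=D(\pm1)$ which preserve $M$. Put $q_x(v,w)=\int_PD(x)^cvw$ for $v,w\in V$. This is a polynomial in $x$, and we claim that
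$$\int_{-1}^1q_x\,dx\ \text{ is nondegenerate on }V.\tag{3.2.1}$$

We may assume $D_\pm$ integral. The tautological class $\eta$ on $\mathbb P(\mathcal O(D_-)\oplus\mathcal O(D_+))$ is ample, and $(\eta-D_-)(\eta-D_+)=0$. Hence
$$\eta^{c+1}=h_c\,\eta-D_-D_+h_{c-1},\qquad h_c:=\sum_{a=0}^cD_-^aD_+^{c-a}=\frac{c+1}2\int_{-1}^1D(x)^c\,dx.$$
By the hard Lefschetz theorem [4], $\eta^{c+1}$ is injective on $V$. The term $D_-D_+h_{c-1}$ kills $V$ for reasons of degree. So $h_c:V\to M^{d+2c}$ is injective, which is (3.2.1).

Such data are stable under products: take the tensor products of the spaces $M$ and $V$, and the sum of the segments. The form on the product is a positive constant times the tensor product of the forms $q_x$.

**3.3. Proof of (3.1).** We may assume that $Z$ is connected and $m\ge1$. Suppose $(-1)^m\alpha^2<0$. Let $Q$ be a smooth quadric of dimension $2m$ with hyperplane class $H$, and let $\delta$ be the difference of its two rulings. Then $H\delta=0$ and $\delta^2=2(-1)^m$. So the product of the numbers $\alpha^2$ and $\delta^2$ is negative.

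*Step 1.* There is a vector bundle $E$ on $Z\times Q$ with $\operatorname{ch}E=r+b\,\alpha\delta$, for some positive integers $r,b$.

Indeed, a multiple of $\alpha\delta$ is the Chern character of a class $[E_1]-[E_2]$. Take exact sequences of vector bundles
$$0\to E_3\to\mathcal O(-a)^s\to E_2\to0,\qquad 0\to\mathcal O(-a)^s\to\mathcal O^{s'}\to E_4\to0.$$
Then $E=E_1\oplus E_3\oplus E_4$ has the required form. Its Chern and Segre classes vanish outside codimensions $0,2m,4m$. In codimension $2m$ they are nonzero multiples of $\alpha\delta$.

Let $P=\mathbb P(E)$, with tautological class $\xi$. Put $d=2m$, $c=2m+r-1$ and $V=\langle\alpha,\delta\rangle$. Let $M$ be spanned by
$$\alpha H^a\xi^e,\quad\delta L^a\xi^e\qquad(0\le a\le2m,\ 0\le e<r).$$
Since $L\alpha=H\delta=0$, this space is stable under $L$, $H$ and $\alpha\delta$, and hence under $\xi$. It satisfies the assumptions of (3.2).

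The class $\xi+t(L+H)$ is ample for large $t$. In the basis $\alpha,\delta$, its form on $V$ is $t^{2m}G_0+G_1$, where
$$G_0=\binom c{2m}\begin{pmatrix}\alpha^2H^{2m}&0\\0&\delta^2L^{2m}\end{pmatrix},\qquad G_1=b'\alpha^2\delta^2\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad b'\in\mathbb Q^\times.$$
These matrices are rational. The eigenvalues of $G_0^{-1}G_1$ are $\pm\theta$, where $\theta^2$ is a negative rational number.

*Step 2.* Let $S$ be the square of an elliptic curve, with fiber classes $F_1,F_2$ and diagonal $\Delta$. For rational $\mu>1$ and $|x|\le1$, the class
$$\mu F_1+F_2+x(\Delta-F_1-F_2)$$
is ample, with square $2(\mu-x^2)$. This gives data as in (3.2), with $M=H^\bullet(S)$ and $V=H^0(S)$.

*Step 3.* Fix a large rational $t_0$, a rational $\tau$, and an integer $\nu>|\tau|$. Apply (3.2.1) to $P^{2\nu}\times S$. Use $t=t_0+\tau x/\nu$ on $\nu$ of the factors $P$, and $t=t_0-\tau x/\nu$ on the others. The resulting matrix is rational, so we may diagonalize $G_0^{-1}G_1$ over $\mathbb C$. We obtain
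$$\int_{-1}^1(\mu-x^2)\varphi_\nu(x)\,dx\ne0\quad\text{for every rational }\mu>1,\tag{3.3.1}$$
where
$$\varphi_\nu(x)=\left[\frac{\big((t_0+\tau x/\nu)^{2m}+\theta\big)\big((t_0-\tau x/\nu)^{2m}-\theta\big)}{t_0^{4m}-\theta^2}\right]^\nu.$$
The polynomial $\varphi_\nu$ has coefficients in $\mathbb Q(\theta)$, and $\varphi_\nu(-x)=\overline{\varphi_\nu(x)}$ for real $x$. So the numbers
$$A_\nu=\int_{-1}^1(1-x^2)\varphi_\nu\,dx,\qquad B_\nu=\int_{-1}^1\varphi_\nu\,dx$$
are rational.

As $\nu\to\infty$, $\varphi_\nu$ tends uniformly on $[-1,1]$ to $e^{\sqrt{-1}\,\omega x}$, where the real number $\omega$ is given by
$$\sqrt{-1}\,\omega=-\frac{4m\,t_0^{2m-1}\theta\,\tau}{t_0^{4m}-\theta^2}.$$
Choose $\tau$ so that $\pi<\omega<4\pi/3$. Then
$$A_\nu\to\frac{4(\sin\omega-\omega\cos\omega)}{\omega^3}>0,\qquad B_\nu\to\frac{2\sin\omega}\omega<0.$$
For large $\nu$, the rational number $\mu=1-A_\nu/B_\nu$ exceeds $1$ and makes the integral in (3.3.1) vanish. This is a contradiction. ∎

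## 4. Algebraic Splittings

**4.1.** Let $Z$ be smooth and projective over $\bar k$, of pure dimension $d$, with a very ample class $L$. The standard conjecture of Lefschetz type says that the inverses of the hard Lefschetz isomorphisms are algebraic. It does not depend on $L$, and holds in dimension $\le2$. It implies that the projectors onto the Lefschetz components are algebraic, and that algebraic endomorphisms of each $H^m(Z)$ have rational characteristic polynomials. See [11] for these facts.

The *modified pairing* $\psi$ on $H^m(Z)$ makes the Lefschetz decomposition orthogonal, and is given by
$$\psi(L^ax,L^ay)=(-1)^{s(s+1)/2}\int_ZL^{d-s}xy\qquad(x,y\in H^s(Z)^{\rm prim},\ s=m-2a).$$
Write $u^*$ for the adjoint of $u$ with respect to $\psi$.

**4.2. Lemma.** *Assume the conjecture of Lefschetz type for $Z$. Then $\psi$ is nondegenerate on the image of every algebraic idempotent $e$ of $H^m(Z)$.*

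*Proof.* If $u$ is algebraic, so is $u^*$. We first show, by the computation of [11, Sect. 3], that
$$\operatorname{Tr}(u^*u)\ge0.\tag{4.2.1}$$
The trace is a sum over the blocks of $u$ for the Lefschetz decomposition. So it suffices to treat an algebraic $u:H^s(Z)^{\rm prim}\to H^{s'}(Z)^{\rm prim}$ with $s\equiv s'\pmod2$.

Write $u(x)=\sum_\nu(\int L^{d-s}xx_\nu)\,y_\nu$ with $x_\nu,y_\nu$ primitive. The class $\sum x_\nu\otimes y_\nu$ is algebraic. Let $\alpha$ be its restriction to the product of smooth linear sections of $Z$ of dimensions $s$ and $s'$. As in (2.3), $\alpha$ is killed by both hyperplane classes. Expanding both sides gives
$$\operatorname{Tr}(u^*u)=(-1)^{(s+s')/2}\alpha^2.$$
So (4.2.1) follows from (3.1).

Suppose that $x\ne0$ lies in the radical of $\operatorname{Im}e$. Then $ex=x$ and $e^*x=0$, so $w=e-e^*$ has the eigenvalue $1$. Let $\pi$ be the projector onto the generalized $1$-eigenspace of $w^2$. It is a rational polynomial in $w^2$, and is therefore algebraic and self-adjoint. Since $w^*=-w$, we get
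$$\operatorname{Tr}\big((w\pi)^*w\pi\big)=-\operatorname{rank}\pi<0,$$
contrary to (4.2.1). ∎

**4.3. Proof of (0.4).** Assume (e). Then $\rho\sigma$ is an algebraic idempotent of $H^m(Y^{(i+1)})$ with image $\operatorname{Im}\rho$. By (4.2), the modified pairing is nondegenerate on $\operatorname{Im}\rho$, so (0.2) applies.

Conversely, assume the conditions of (0.2), and the conjecture of Lefschetz type for all strata. Fix a generator of $\mathbb Q_l(1)$. Let $\mathcal A$ be the $\mathbb Q$-algebra of endomorphisms of $C=\bigoplus C_i^j$ induced by algebraic correspondences between the strata. Traces on $\mathcal A$ are rational.

Let $\mathcal N$ be the kernel of the form $\operatorname{Tr}(uv)$ on $\mathcal A$. It is the ideal of numerically trivial correspondences. Its elements are nilpotent endomorphisms, so it is a nilpotent ideal. The quotient $\mathcal A/\mathcal N$ is semisimple by [9]. Put
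$$\bar C=\bigoplus_{s\ge0}\mathcal N^sC/\mathcal N^{s+1}C.$$
This is a module over $\mathcal A/\mathcal N$, and each $u\in\mathcal A$ has the same characteristic polynomial on $C$ and on $\bar C$.

Given $u\in\mathcal A$, choose $v\in\mathcal A$ with $uvu\equiv u$ modulo $\mathcal N$. On $\bar C$, the element $uv$ is an idempotent with the same image as $u$. Thus its eigenvalues are $0$ and $1$, and
$$\operatorname{rank}(u|\bar C)=\operatorname{Tr}(uv)\le\operatorname{rank}(u|C).\tag{4.3.1}$$
Transposition is an anti-automorphism of $\mathcal A$ preserving traces. By (4.3.1) it preserves ranks on $\bar C$.

The projectors onto the $C_i^j$ and the operators $L^{-a}$ belong to $\mathcal A$. Hence $\bar C$ is a direct sum of Lefschetz modules $\bar C_i$, and (1.2) applies to $\rho,\gamma$ acting on them. Let $\bar I_i(a)$ and $\bar J_i(a)$ be the corresponding primitive spaces.

By (2.5), $T$ has at least $\dim I_i(a)$ nonzero eigenvalues, counted with multiplicity. The inclusions in (2.5) come from identities in $\mathcal A$, so they hold on $\bar C$ too. In particular the image of $T^2$ on $\bar C_i^{-a}$ lies in $\bar I_i(a)$. Arguing likewise with $T'$, we get
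$$\dim\bar I_i(a)\ge\dim I_i(a),\qquad\dim\bar J_i(a)\ge\dim J_i(a).$$

Let $u$ be any component $C_{i-1}^j\to C_i^{j+1}$ of $\rho$. By (1.2), these inequalities give $\operatorname{rank}(u|\bar C)\ge\operatorname{rank}(u|C)$. So equality holds in (4.3.1), which means that $uv$ is unipotent on $\operatorname{Im}u\subset C$. Its inverse there is $p(uv)$ for some polynomial $p$ with rational coefficients. Then $\sigma=v\,p(uv)$ is algebraic and $u\sigma u=u$. This proves (e), a condition which does not involve $L$. ∎

## 5. Frobenius Eigenvalues

**5.1.** Let $q=|k|$, and fix a square root of $q$ in $\bar{\mathbb Q}_l$. On a space of weight $w$, divide the Frobenius action by $q^{w/2}$. Then $L,N,\rho,\gamma$ are equivariant and the pairings are invariant. Call a virtual Frobenius module *symmetric* if each eigenvalue $\lambda$ has the same multiplicity as $\lambda^{-1}$.

**5.2. Proposition.** *Under the hypothesis of* (0.3), *each $I_i(0)$ is symmetric.*

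*Proof.* Every $M_i^j$ is symmetric, by hard Lefschetz and duality on the strata. For $j<0$, (0.3) and (2.1.1) give
$$H_i^j\cong H_{-i}^j\cong H_{-i}^{-j}\cong(H_i^j)^\vee.$$
Hence, for every integer $i$, the class
$$[B_i^0]=\sum_{s\ge1}(-1)^{s-1}\big([M_{i+s}^{-s}]-[H_{i+s}^{-s}]\big)$$
is symmetric. For $i\ge1$, (2.2.1), (2.2.2) and (1.3)(i) give
$$[B_{-i}^0]-[B_i^0]=[\rho C_{i-1}^{-1}]-[\rho\gamma C_i^{-2}]=\sum_{a\ge0}[I_i(2a)].$$
The terms with $a>0$ are nondegenerate by (2.4), hence symmetric. So the remaining term is symmetric. ∎

**5.3. Proof of (0.5).** Choose a flag over $R$. We prove (0.1) for $X_a$ by descending induction on $a$.

Suppose it holds for $X_{a+1},\dots,X_n$. By (2.3), the space $I=I_i(a)$ of $X$ is the space $I_i(0)$ of $X_a$. It is symmetric by (5.2). By (0.3), it suffices to show that $I$ is nondegenerate.

Let $P=H^m(Y^{(i+1)})^{\rm prim}$ be the primitive cohomology containing $I$. If $m=0$, then $I$ is defined over $\mathbb Q$, where the pairing is positive definite. If $m=1$, nondegeneracy follows from the theory of polarized abelian varieties, see [14] and [15, 2.6].

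Let $m\ge2$, and suppose that $\lambda$ is an eigenvalue on $I\cap I^\perp$. As $P/I$ is dual to $I^\perp$, the eigenvalue $\lambda^{-1}$ occurs on $P/I$. By symmetry it also occurs on $I$. It is therefore a multiple eigenvalue on $P$, contrary to the hypothesis. ∎
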